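# Calabi–Yau structures on microsheaves and their lift to algebraic K-theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a canonical local fundamental class for microsheaves on any subanalytic isotropic subset of a contact manifold with Maslov data, over any commutative ring spectrum. We prove that it satisfies Poincaré–Verdier duality. In particular, the microsheaf categories of every Weinstein pair with $c_1=0$ carry a strong relative Calabi–Yau structure over $\mathbb Z$, with no polarization or arboreal skeleton required. The class exists for every finitary localizing invariant, including algebraic K-theory. We deduce a $K_2$-Lagrangian property for Legendrian surfaces and an obstruction for a variety to be mirror to a Weinstein manifold.

## 1. Introduction

### Previous results

For a Weinstein manifold $X$ with stop $F$, the functor from the category of $F$ to that of $(X,F)$ is expected to carry a relative Calabi–Yau structure in the sense of Brav–Dyckerhoff [BD1]. The following cases were known.

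- Ganatra [Ga] treated wrapped Fukaya categories without stops, with ordinary coefficients.
- Shende–Takeda [ST] treated arboreal skeleta. These exist in the presence of a polarization [AEN], but not in general [ALW].
- Kuo–Li [KL] treated cotangent bundles with arbitrary compact subanalytic stops, allowing spectral coefficients.

More recently, Christ–Lampetti [CL] treated constructible sheaves on stratified manifolds, and Li–Zhang [LZ] described the circle action for arbitrary microsupport conditions in cotangent bundles. We prove the general statement for microsheaves, in a local form that also applies to K-theory.

### Setting

Fix an $E_\infty$-ring $R$. Categories are $R$-linear stable $\infty$-categories. Let $(Y,\xi)$ be a cooriented real analytic contact manifold of dimension $2d+1$.

A *microsheaf theory* on $Y$ is a sheaf of categories $\mu$ that is isomorphic, in Darboux charts, to the sheaf $\mu sh$ of microsheaves on $J^1\mathbb R^d\subset S^*\mathbb R^{d+1}$. Nadler–Shende [NS, Theorem 1.1] attach one to every Maslov datum, and in particular to every stable polarization.

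Let $\mathcal I$ be the filtered poset of closed subanalytic isotropic subsets of $Y$. For $\Lambda\in\mathcal I$, let $\mu_\Lambda\subset\mu$ consist of the objects supported on $\Lambda$. A point of $\Lambda$ is *regular* if $\Lambda$ is a smooth Legendrian near it. Using the left adjoints of restrictions and inclusions, $\mu_\Lambda(U)$ is covariant in $U$ and contravariant in $\Lambda$.

Let $E$ be a localizing invariant of dualizable categories that commutes with filtered colimits and takes values in a presentable stable category [Ef]. The main examples are K-theory and Hochschild homology $HH=HH(-/R)$ with its circle action [HSS]. Put $\mathbf 1=E(\mathrm{Mod}_R)$.

There is a constructible sheaf $H_\Lambda$ on $\Lambda$ with natural maps
$$\Gamma_c(U;H_\Lambda)\to E(\mu_\Lambda(U))$$
that are isomorphisms for small conical neighbourhoods $U$ (Lemma 3.1). Define
$$o_\Lambda=\lim_{\Lambda'\in\mathcal I}\,H_{\Lambda'}|_\Lambda ,$$
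and let $a:o_\Lambda\to H_\Lambda$ be the projection.

### Results

**Theorem A (fundamental class).**

1. This inverse system is locally pro-constant, and $o_\Lambda$ is a local system with stalk $\mathbf 1[d]$. It is natural in $E$ and compatible with shrinking $Y$ or $\Lambda$.
2. The map $a$ is invertible at regular points, and this characterizes it. Precisely, let $\mathcal L$ be a local system on $Y$. Any family of maps $\mathcal L|_\Lambda\to H_\Lambda$, natural in $\Lambda$ and invertible at regular points, factors uniquely through a natural family of isomorphisms $\mathcal L|_\Lambda\simeq o_\Lambda$.
3. If $\mu$ comes from a stable polarization $\ell$ of virtual rank $d$, then $o_\Lambda\simeq \mathbb S^\ell\otimes\mathbf 1$, where $\mathbb S^\ell$ is the associated bundle of spheres.
4. Let $R=\mathbb Z$ and $E=HH$. Suppose $\mu$ comes from a Maslov datum whose grading is induced by a trivialization of $\det_{\mathbb C}\xi$. Then $o_\Lambda\simeq\mathbb Z[d]$ equivariantly, uniquely up to a sign on each component.

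For $\mathcal C=\mu_\Lambda(\Lambda)$, let $\mathrm{End}(\mathcal C)$ denote the category of colimit-preserving endofunctors, that is, of bimodules. The Hochschild cohomology and homology of $\Psi\in\mathrm{End}(\mathcal C)$ localize to sheaves $\mathcal H^*(\Psi)$ and $\mathcal H_*(\Psi)$ on $\Lambda$ (§6).

**Theorem B (duality).** For every $\mu$, $\Lambda$ and $\Psi$, cap product with $a$ is an isomorphism of sheaves
$$o^{HH}_\Lambda\otimes\mathcal H^*(\Psi)\xrightarrow{\sim}\mathcal H_*(\Psi).$$

An *orientation* is an $S^1$-equivariant isomorphism $R[d]\simeq o^{HH}_\Lambda$.

Call $\Lambda$ *collared* if, outside a compact set, it is a product collar $\partial\Lambda\times(-1,\infty)$ on which $\mu_\Lambda$ is pulled back from $\partial\Lambda$. Here $\partial\Lambda$ is a compact polyhedron, possibly empty. Put
$$U_\infty=\partial\Lambda\times(0,\infty),\qquad \Lambda_c=\Lambda\setminus U_\infty,\qquad \mathcal B=\mu_\Lambda(U_\infty).$$
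Let $l:\mathcal B\to\mathcal C$ be left adjoint to the restriction $r$.

**Theorem C (Calabi–Yau structures).** If $\Lambda$ is collared, then $\mathcal B$ and $\mathcal C$ are smooth. An orientation determines a strong relative $d$-Calabi–Yau structure on $l$, whose boundary is a strong $(d-1)$-Calabi–Yau structure on $\mathcal B$. In particular,
$$\mathrm{Id}_{\mathcal C}^![d]\simeq\mathrm{cofib}(lr\to \mathrm{Id}).$$
These structures are compatible with stop removal and with gluing along collars.

The main example is the relative core $\Lambda\subset X\times\mathbb R$ of a Weinstein pair $(X^{2d},F)$. It is subanalytic after a deformation [GPS, §7]. Theorem A supplies an orientation over $\mathbb Z$ whenever $c_1(X)=0$, and over any $R$ for an $R$-oriented stable polarization. In the stably polarized case over $\mathbb Z$, the compact objects of $\mathcal B$ and $\mathcal C$ form $\mathrm{Perf}\,\mathcal W(F)^{op}$ and $\mathrm{Perf}\,\mathcal W(X,F)^{op}$ [GPS, Theorem 1.4]. In characteristic zero, [BD2] then gives shifted symplectic and Lagrangian structures on the moduli of objects of $\mathcal B$ and $\mathcal C$.

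**Theorem D (lift to K-theory).** Let $\Lambda$ be collared.

1. If $\mu$ comes from a stable framing of $\xi$, the Calabi–Yau class is the Chern character of a canonical class in $K_d(\mathcal C,\mathcal B)$.
2. Let $R=\mathbb Z$ and fix an orientation. If $\mu$ comes from a stable polarization, or if $d\le5$, then a positive multiple of the Calabi–Yau class comes from $K_d(\mathcal C,\mathcal B)$.

**Corollary E.** Let $\Lambda$ be collared and oriented over $\mathbb Z$. Suppose its collar is regular, $\partial\Lambda=\Sigma$ is a closed manifold of dimension $m\le4$, and $\mu_\Lambda$ is identified with local systems on the collar. Let $\mathcal O$ be a commutative ring and $\rho$ a local system of finite projective $\mathcal O$-modules on $\Sigma$. If $\rho$ extends to a microsheaf on $\Lambda$ with perfect microstalks, then
$$\rho_*[\Sigma]=0\in K_m(\mathcal O)\otimes\mathbb Q .$$
For a surface and $\rho$ of rank one, with holonomies $x_i,y_i$ along a symplectic basis, this says that $\sum_i\{x_i,y_i\}$ is torsion.

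Such $K_2$ relations were known for A-polynomials [CCGLS] and for moduli of flat connections on 3-manifolds [DGG]. Corollary E gives them for every Legendrian surface with brane data in the boundary of a Weinstein 6-manifold with $c_1=0$.

**Corollary F.** In the situation of Theorem D(2), let $\Lambda$ be compact and $d>0$. Suppose $\mathcal C^\omega\otimes\mathbb C\simeq\mathrm{Perf}(\check X)$ for a smooth connected complex variety $\check X$. Then $\dim\check X=d$, and $\check X$ has a nowhere vanishing volume form that is a rational linear combination of forms $d\log f_1\wedge\dots\wedge d\log f_d$, with the $f_i$ rational functions. Every normal crossings compactification of $\check X$ has a zero-dimensional boundary stratum.

For instance, the complement of a smooth cubic in $\mathbb P^2$ is not the algebraic mirror of any Weinstein manifold with an oriented stable polarization.

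All our constructions are sheaf-theoretic. We do not compare them with the Floer-theoretic Orlov functor or open–closed map.

### Method

In a chart, we obtain the fundamental class from Efimov's computation of localizing invariants of categories of *all* sheaves. We then show that it becomes an isomorphism in the limit over all $\Lambda$. This makes it intrinsic, so no gluing data have to be constructed. The result is a dual, spectrum-level form of Kashiwara's characteristic cycle theorem [KS, Ch. IX]. Related ideas appear in Beilinson [Be] and, for $K_0$, in Lazarev [La].

## 2. Results used

We use microlocal sheaf theory [KS] with coefficients in $R$, as justified in [RS, NS]. Let $M=\mathbb R^n$ with $n=d+1$. Subsets of $S^*M$ are identified with conic subsets of $T^*M\setminus 0$. A functor is *bicontinuous* if it preserves limits and colimits.

**(F1) Cut-offs** [Z1, GV]. For closed conic $Z\subset T^*M$, the inclusion $\mathrm{Sh}_Z(M)\subset\mathrm{Sh}(M)$ is bicontinuous. For conic open $\Omega$, identify
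$$\mathrm{Sh}(M;\Omega)=\mathrm{Sh}(M)/\mathrm{Sh}_{\Omega^c}(M)$$
with the left orthogonal of $\mathrm{Sh}_{\Omega^c}(M)$. Both kinds of category are dualizable and satisfy the Künneth formula for products. For $\Omega\subset S^*M$, if $\mathrm{Hom}(G,F)=0$ for all $G$ with $SS^\infty(G)\subset\Omega$, then $SS^\infty(F)\cap\Omega=\emptyset$.

For $Z$ closed and conic in $\Omega$, put
$$P_Z(\Omega)=\mathrm{Sh}_{Z\cup\Omega^c}(M)/\mathrm{Sh}_{\Omega^c}(M).$$
Restrictions and inclusions between these categories are bicontinuous. Their left adjoints give natural exact sequences of dualizable categories
$$\mathrm{Sh}(M;\Omega\setminus Z)\to\mathrm{Sh}(M;\Omega)\to P_Z(\Omega).\tag{1}$$
The sheafification of $P_Z$ is $\mu sh_Z$.

**(F2) Isotopies** [GKS, Ku]. A compactly supported contact isotopy $\varphi_t$ lifts to autoequivalences $\Phi_t$ of $\mathrm{Sh}(M)$ that move $SS^\infty$ by $\varphi_t$. If its Hamiltonian $h$ is nonnegative, there are natural maps $c_F:F\to\Phi_tF$ for $t\geq0$. They are invertible when $SS^\infty(F)$ misses $\operatorname{supp}h$. Every germ of a coorientation-preserving contactomorphism of $J^1\mathbb R^d$ is realized by a compactly supported contact isotopy.

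**(F3) Triangulations** [KS, Ch. VIII; Cz; GPS, §4]. A compact subanalytic isotropic $\Lambda\subset S^*M$ lies in
$$Z_{\mathcal S}=\bigcup_{\sigma\in\mathcal S}T^*_\sigma M$$
for some subanalytic Whitney triangulation $\mathcal S$. The category $\mathrm{Sh}_{Z_{\mathcal S}}$ consists of the $\mathcal S$-constructible sheaves.

A *star* at a point $x$ of a triangulated space means the open star of its simplex, possibly shrunk linearly towards $x$. On a star $V$, the category $\mathrm{Sh}_{Z_{\mathcal S}}(V)$ is the category of representations of a finite poset with a least element. For small stars at $x$, the subcategory $\mathrm{Sh}_\Lambda(V)$ defined by $SS^\infty\subset\Lambda$ is independent of $V$.

**(F4) Microsheaves** [Na, §3; NS; KL, §3.1]. For subanalytic isotropic $\Lambda$, $\mu sh_\Lambda$ is a constructible sheaf of compactly generated categories. In particular, for a suitable triangulation, its sections on a star equal its stalk at the centre. Restrictions, the inclusions $\mu sh_\Lambda\subset\mu sh_{\Lambda'}$, and the functors $P_\Lambda\to\mu sh_\Lambda$ are bicontinuous. The stalk at a regular point is $\mathrm{Mod}_R$. An object vanishing at all regular points is zero.

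**(F5) Microlocal Hom** [KS, 6.1.2 and 8.4.14]. The Hom sheaf of $\mu sh$ is $\mu hom$. Let $F,G$ be constructible with perfect stalks. Then so is $\mu hom(F,G)$, and $\mu hom(F,G\otimes N)=\mu hom(F,G)\otimes N$ for $N\in\mathrm{Mod}_R$. On $S^*M$ there is a natural isomorphism
$$\mathbb D\,\mu hom(F,G)\simeq\mu hom(G,F)[d],$$
where $\mathbb D$ is the Verdier dual.

**(F6) Efimov's theorems** [Ef, Theorem 6.11 and Proposition 4.21; see also Z2]. Naturally in open $U\subset M$, we have $E(\mathrm{Sh}(U))\simeq\Gamma_c(U;\mathbf 1)$. For every dualizable $\mathcal A$, we have $E(\mathrm{Sh}_{\mathbb R\times(-\infty,0]}(\mathbb R)\otimes\mathcal A)=0$.

## 3. Three lemmas

### Cosheafification

Verdier duality $F\mapsto\Gamma_c(-;F)$ identifies sheaves with cosheaves [Lu, 5.5.5.1]. The inclusion of cosheaves into precosheaves preserves colimits. Hence each precosheaf $P$ has a universal sheaf $P^\sharp$ with a map $\Gamma_c(-;P^\sharp)\to P$.

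For a coefficient object $T$, let $P^T=\mathrm{map}(P(-),T)$, a presheaf of spectra. Call $P\to Q$ a *local equivalence* if every $Q^T\to P^T$ is an isomorphism on stalks.

**Lemma 3.1.**

(a) On a manifold, a local equivalence induces $P^\sharp\simeq Q^\sharp$.

(b) The sheaf $H_\Lambda:=E(\mu_\Lambda(-))^\sharp$ is constructible and supported on $\Lambda$. On stars $V$, $\Gamma_c(V;H_\Lambda)=E(\mu_\Lambda(V))$.

*Proof.* (a) Let $N$ be the cofibre and $L$ a cosheaf. By Yoneda, $\mathrm{map}(L,N)$ is an end of the spectra $\mathrm{map}(N^T,L^{T'})$. These vanish because $L^{T'}$ is a sheaf, $N^T$ has zero stalks, and manifolds are hypercomplete.

(b) On the basis of stars, $E(\mu_\Lambda(-))$ factors through the face poset. It therefore agrees there with a constructible cosheaf $L$. By hypercompleteness, a cosheaf is left Kan extended from any basis. We obtain a local equivalence $L\to E(\mu_\Lambda(-))$, and (a) applies. ∎

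### General position

On $J^1\mathbb R^d$, with contact form $dz-y\,dx$, a symmetric matrix $Q$ defines the contactomorphism
$$\varphi_Q(x,y,z)=(x-Qy,\;y,\;z-\tfrac12y\cdot Qy).$$

**Lemma 3.2.** Let $\Lambda\subset J^1\mathbb R^d$ be compact, subanalytic and isotropic. There are $Q_0,\dots,Q_d$ with the following property: for every $q\in\Lambda$, some $\varphi_{Q_i}(\Lambda)$ meets the cosphere fibre through $\varphi_{Q_i}(q)$ in a finite set.

*Proof.* Let $Q$ range over a closed ball of dimension $m=d(d+1)/2$. Fix $q=(x_0,y_0,z_0)$.

Suppose $\lambda=(x,y,z)\ne q$ is sent to the same fibre as $q$. Then $y\neq y_0$ and $x-x_0=Q(y-y_0)$. This is a codimension $d$ condition on $Q$. Since $\dim\Lambda\le d$, such pairs $(\lambda,Q)$ form a subanalytic set of dimension at most $m$. So the matrices that are *bad* for $q$, meaning that the intersection is infinite, form a set of dimension at most $m-1$.

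The tuples $(q,Q_0,\dots,Q_d)$ with every $Q_i$ bad for $q$ thus form a subanalytic set of dimension at most $d+(d+1)(m-1)$. This is less than $(d+1)m$, so its projection misses some $(Q_0,\dots,Q_d)$. ∎

### A local model

The next proof uses the doubling idea of Guillermou [Gu] and Nadler–Shende [NS].

**Lemma 3.3.** Let $\Lambda\subset S^*M$ be compact, subanalytic and isotropic, with $\Lambda\cap S^*_xM=\{p\}$. For small stars $V$ at $x$,
$$P_\Lambda(S^*V)=\mathrm{Sh}_\Lambda(V)/\mathrm{Loc}(V)\xrightarrow{\sim}(\mu sh_\Lambda)_p .$$
The system $\{P_\Lambda(\Omega)\}_{\Omega\ni p}$ is ind-isomorphic to this category through bicontinuous functors.

*Proof.* Fix a small star $V_0$ and an open set $\Omega$ with $p\in\Omega\subset S^*V_0$. Choose $h\ge0$, compactly supported in $\Omega$, that generates the geodesic flow near $p$.

For small $\epsilon>0$, the set $\varphi_\epsilon\Lambda$ misses $S_x^*M$. Indeed, an intersection would come from a point of $\Lambda$ near $p$ that is conormal to the sphere of radius $\epsilon$ about $x$. The microlocal Bertini–Sard theorem [KS, 8.3.12] excludes this. Choose a star $V\subset V_0$ with $\varphi_\epsilon\Lambda\cap S^*V=\emptyset$.

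For any $F$, the fibre of $c_F:F\to\Phi_\epsilon F$ has $SS^\infty$ contained in $\operatorname{supp}h$. To see this, let $SS^\infty(G)$ miss $\operatorname{supp}h$. For $f:G\to F$ we have $c_F\circ f=\Phi_\epsilon(f)\circ c_G$, and $c_G$ is invertible. So $c_F$ induces an isomorphism on $\mathrm{Hom}(G,-)$, and (F1) applies.

Now suppose $SS^\infty(F)\cap\Omega\subset\Lambda$. Then $SS^\infty(\mathrm{fib}\,c_F)\subset\Lambda\cup\varphi_\epsilon\Lambda$, so
$$w(F)=\mathrm{fib}(c_F)|_V$$
lies in $\mathrm{Sh}_\Lambda(V)$. The functor $w$ is bicontinuous and kills $\mathrm{Sh}_{\Omega^c}(M)$. It thus induces a bicontinuous functor $P_\Lambda(\Omega)\to P_\Lambda(S^*V)$.

The cone of $w(F)\to F|_V$ is $\Phi_\epsilon F|_V$. It has no microsupport in $\Omega\cap S^*V$, and it is locally constant if $F|_{V_0}\in\mathrm{Sh}_\Lambda(V_0)$. Hence in
$$P_\Lambda(S^*V_0)\to P_\Lambda(\Omega)\xrightarrow{w}P_\Lambda(S^*V)\to P_\Lambda(\Omega\cap S^*V)$$
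both composites of two consecutive arrows are the restrictions. The system $\{P_\Lambda(S^*V)\}$ is constant by (F3), and the colimit of $\{P_\Lambda(\Omega)\}$ is the stalk. ∎

The quotient functor in Lemma 3.3 has the fully faithful right adjoint $F\mapsto\mathrm{cofib}(R_V\otimes F_x\to F)$, which is bicontinuous. For $\Lambda\subset Z_{\mathcal S}$ we obtain a bicontinuous full embedding
$$s:(\mu sh_\Lambda)_p\hookrightarrow \mathcal D:=\mathrm{Sh}_{Z_{\mathcal S}}(V),\tag{2}$$
such that the germ of $s(F)$ at $p$ is $F$.

**Corollary 3.4.** Let $\Lambda\subset S^*M$ be locally contactomorphic to a subanalytic isotropic set. Then $E(\mu sh_\Lambda(-))\to E(P_\Lambda(-))$ is a local equivalence, and every stalk of $\mu sh_\Lambda$ is smooth.

*Proof.* By Lemma 3.2 and (F2), we may assume the hypotheses of Lemma 3.3. Passing to left adjoints and applying $E$ gives the first claim. For the second, let $s^L$ be left adjoint to $s$. The category $\mathcal D$ is smooth, so
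$$\mathrm{Hom}(\mathrm{Id},\Psi)=\mathrm{Hom}(\mathrm{Id}_{\mathcal D},s\Psi s^L)$$
commutes with colimits in $\Psi$. ∎

## 4. The fundamental class in a chart

For conic open $\Omega\subset T^*M$, put
$$A(\Omega)=E(\mathrm{Sh}(M;\Omega)),\qquad L(\Omega)=\Gamma_c(\Omega;\mathbf 1)[n]=\Omega_+\otimes\mathbf 1[-n].$$

A *box* is a set $\mathbb R^n\times\gamma_1\times\dots\times\gamma_n\subset T^*U$, where $U\cong\mathbb R^n$ is a smooth chart and each $\gamma_i$ is $\mathbb R$ or an open half-line based at $0$. Boxes are contractible and form a basis of the conic topology. To obtain a small box around a nonzero covector, choose linear coordinates whose positive orthant is a narrow cone around it, take a small cube, and reparametrize each coordinate.

**Proposition 4.1.** There is a natural map $\alpha:L\to A$ that is invertible on boxes.

*Proof.* For a box $\Omega$ over $U$, consider
$$L(\Omega)\to L(T^*U)=\Gamma_c(U;\mathbf 1)\simeq A(T^*U)\leftarrow A(\Omega).$$
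The first arrow is invertible by contractibility. The last is invertible by the Künneth formula and (F6), applied one coordinate at a time. The zigzag is natural for inclusions of boxes.

The boxes inside a conic open set that contain a given point form a cofiltered poset. By [Lu, A.3.1], $L$ is therefore left Kan extended from boxes, and the isomorphism on boxes extends uniquely to $\alpha$. ∎

For closed conic $Z$, sequence (1) gives
$$\alpha_Z:\Gamma_c(Z\cap\Omega;\mathbf 1)[n]\to E(P_Z(\Omega)),$$
naturally in $Z$ and $\Omega$. Let $\delta_Z(\Omega)$ be its cofibre.

**Lemma 4.2.**

(a) If $N\subset U$ is a closed, contractible, subanalytic $C^1$ submanifold, then $\delta_{T^*_NM}(T^*U)=0$.

(b) If $V$ is a star of a Whitney triangulation $\mathcal S$, then $\delta_{Z_{\mathcal S}}(T^*V)=0$.

*Proof.* (a) Put $Z=T_N^*M$. The source of $\alpha_Z$ is the homology of the contractible manifold $Z$, and its target is $E(\mathrm{Loc}\,N)$. Neither changes if we shrink to a smooth chart in which $(U,N)=(\mathbb R^n,\mathbb R^k)$.

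Let $u_i$ be the $i$-th fibre coordinate for $i\le k$, and the $i$-th base coordinate for $i>k$. Then $Z=\{u=0\}$. For $I\subset\{1,\dots,n\}$, the set
$$O_I=\{u_i\neq0\text{ for all }i\in I\}$$
is a disjoint union of $2^{|I|}$ boxes.

In one variable, $\mathrm{Sh}(\mathbb R;u\ne0)$ is the product of $\mathrm{Sh}(\mathbb R;u>0)$ and $\mathrm{Sh}(\mathbb R;u<0)$. These two subcategories generate it. They are mutually orthogonal because their objects have microsupport in $u\geq0$ and $u\le0$ respectively. By Künneth and Proposition 4.1, $\alpha$ is invertible on every $O_I$.

The total cofibre of the cube $I\mapsto L(O_I)$ is $\Gamma_c(Z;\mathbf 1)[n]$. By Künneth, the total cofibre of $I\mapsto A(O_I)$ is
$$E\Big(\bigotimes_i\mathrm{Sh}_{u_i=0}(\mathbb R)\Big)=E(\mathrm{Sh}_Z(U)).$$
So $\alpha_Z$ is invertible.

(b) Build $V$ through open subsets, adding one stratum at a time. If $V''=V'\sqcup\sigma$ is one step, then
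$$\mathrm{Sh}_{Z_{\mathcal S}}(V')\to\mathrm{Sh}_{Z_{\mathcal S}}(V'')\to\mathrm{Loc}(\sigma)$$
is exact. So is the corresponding sequence of compactly supported cochains. Hence
$$\delta_{Z_{\mathcal S}}(T^*V')\to\delta_{Z_{\mathcal S}}(T^*V'')\to\delta_{T^*_\sigma M}(T^*V'')$$
is a cofibre sequence. The strata of $V$ are contractible, so (a) and induction finish the proof. ∎

Now work on $S^*M$, where $L=\Gamma_c(-;\mathbf 1[d])$. Lemma 3.1 and Corollary 3.4 give $E(P_\Lambda)^\sharp=H_\Lambda$. So $\alpha_\Lambda$ induces a cofibre sequence of sheaves, natural in $\Lambda$:
$$\mathbf 1_\Lambda[d]\to H_\Lambda\to D_\Lambda:=\delta_\Lambda^\sharp.\tag{3}$$

By Proposition 4.1, $L$ is the cosheafification of $A$. Thus (3) is determined by the categories $\mathrm{Sh}(M;\Omega)$ and their inclusions. By (F2), a compactly supported contact isotopy therefore identifies $D_\Lambda$ with $D_{\varphi\Lambda}$, naturally in $\Lambda$.

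The costalk of $D_\Lambda$ at $q$ is $\Gamma_c(W;D_\Lambda)$, for $W$ a small star at $q$.

**Proposition 4.3.**

(a) $D_\Lambda$ vanishes near regular points.

(b) Suppose $q$ is isolated in the intersection of $\Lambda$ with its cosphere fibre, and $\Lambda\subset Z_{\mathcal S}$ near $q$. Then $D_{Z_{\mathcal S}}\to D_\Lambda$ is null on costalks at $q$.

*Proof.* (a) By contact invariance, take $\Lambda$ near the given point $q$ to be $Z=T^*_NM$, for a hyperplane $N$. The functor $\mathrm{Loc}(N)\to(\mu sh_Z)_q$ is an equivalence. The cone over $W\cap\Lambda$ is a contractible open subset of the contractible manifold $Z$. So $\Gamma_c(W;D_\Lambda)\to\delta_Z(T^*M)$ is an isomorphism. Its target vanishes by Lemma 4.2(a).

(b) Shrink $\Lambda$ so that Lemma 3.3 applies at $q$, and let $Z$ be the union of $\Lambda$ with the zero section. Take a small star $V$ at the base point of $q$, and a small star $W\subset S^*V$ at $q$. We claim that both maps
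$$\Gamma_c(W;D_\Lambda)\to\delta_Z(S^*V)\to\delta_Z(T^*V)$$
are isomorphisms.

For the first map, the $E$-terms agree by Lemma 3.3. The cochain terms agree by the local conic structure theorem: as $V$ shrinks, the sets $\Lambda\cap S^*V$ are the small sublevel sets of a continuous nonnegative subanalytic function vanishing only at $q$. The cofibre of the second map is $\delta_{T^*_VV}(T^*V)$, which vanishes by Lemma 4.2(a).

By naturality, the composite
$$\Gamma_c(W;D_{Z_{\mathcal S}})\to\Gamma_c(W;D_\Lambda)\simeq\delta_Z(T^*V)$$
factors through $\delta_{Z_{\mathcal S}}(T^*V)$. This is zero by Lemma 4.2(b). ∎

## 5. Proof of Theorem A

**Part (1).** Let $\Omega$ be an open ball whose closure lies in an analytic Darboux chart on which $\mu\simeq\mu sh$. We claim:

> For every $\Lambda\in\mathcal I$ there is $\Lambda'\supset\Lambda$ in $\mathcal I$ such that $D_{\Lambda'}\to D_\Lambda$ is null on $\Omega$.

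Apply Lemma 3.2 to $\Lambda\cap\overline\Omega$. Choose triangulations $\mathcal S_i$ with $\varphi_{Q_i}(\Lambda\cap\overline\Omega)\subset Z_{\mathcal S_i}$, and put
$$\Lambda^+=\Lambda\cup\bigcup_{i=0}^d\big(\overline\Omega\cap\varphi_{Q_i}^{-1}Z_{\mathcal S_i}\big)\in\mathcal I.$$
By Proposition 4.3(b) and contact invariance, $D_{\Lambda^+}\to D_\Lambda$ is null on every costalk in $\Omega$.

Repeat this construction $d+1$ times, and triangulate the largest resulting set compatibly with all the sheaves involved. Their cosheaves become functors on a poset of height at most $d$, connected by $d+1$ objectwise null maps.

The bar resolution filters any such functor in $d+1$ steps, with graded pieces that are sums of functors left Kan extended from single objects. An objectwise null map kills every map out of such a piece. Each successive map therefore kills one more step of the filtration, so the composite is null. This proves the claim.

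By (3), the system $\{H_{\Lambda'}|_\Lambda\}$ is thus pro-isomorphic on $\Omega$ to the constant system $\mathbf 1_\Lambda[d]$. Limits of sheaves commute with restriction to open sets, and pro-constant limits commute with every functor. This proves (1).

**Part (2).** In a chart, $a$ is the first map of (3). It is invertible at regular points by Proposition 4.3(a).

Since $\mathcal I$ is filtered, its diagonal is cofinal in $\mathcal I\times\mathcal I$. Regarding all sheaves as sheaves on $Y$, we get
$$\lim_\Lambda\mathrm{Map}(\mathcal L,o_\Lambda)=\lim_{\Lambda,\Lambda'}\mathrm{Map}(\mathcal L,H_{\Lambda'}|_\Lambda)=\lim_\Lambda\mathrm{Map}(\mathcal L,H_\Lambda).$$
This gives the unique factorization, which is invertible at regular points.

For an arbitrary $q\in\Lambda$, choose a closed analytic Legendrian disc $\Lambda_1$ with $q$ in its interior. The stalks at $q$ of $o_\Lambda$, $o_{\Lambda\cup\Lambda_1}$ and $o_{\Lambda_1}$ agree, compatibly with the maps from $\mathcal L_q$. So the factorization is invertible at $q$.

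**Part (3).** Recall the definition of the polarized theory [Sh, NS]. One embeds $Y$ in some $J^1\mathbb R^N$. The polarization gives a Lagrangian subbundle $\sigma$ of the normal bundle with $\ell+\sigma=\mathbb R^N$ stably. Thickening along $\sigma$ gives an open disc bundle $\Lambda^\sigma\to\Lambda$, locally contactomorphic to $\Lambda\times\mathbb R^{N-d}$. Then $\mu_\Lambda(U)=\mu sh_{\Lambda^\sigma}(U^\sigma)$.

By Corollary 3.4, the construction of §4 applies to $\Lambda^\sigma$. It gives
$$\Gamma_c(U;\mathbb S^\ell\otimes\mathbf 1)=\Gamma_c(U^\sigma;\mathbf 1[N])\to E(\mu_\Lambda(U)),$$
naturally in $U$ and $\Lambda$. This map is invertible on small discs at regular points by Proposition 4.3(a). Now apply (2).

**Part (4).** The automorphism space of $\mathbb Z[d]$ with trivial circle action is the discrete group $\{\pm1\}$. So it suffices to trivialize $o_\Lambda$ on every finite graph in $\Lambda$.

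Let $W\subset Y$ be a neighbourhood that deformation retracts onto the graph. On $W$, the trivialization of $\det\xi$ lifts to a framing of $\xi$. Its real part is a trivial polarization inducing the same grading. Maslov data over $\mathbb Z$ with a given grading form a torsor under $H^2(W;\mathbb Z/2)$ [Gu; NS, §1], and this group is zero. Thus $\mu|_W$ is the theory of that polarization, and (3) applies. ∎

## 6. Proof of Theorem B

Take $E=HH$. For open $V\subset\Lambda$, let $r_V:\mathcal C\to\mathcal C_V=\mu_\Lambda(V)$ be restriction, with left adjoint $l_V$. Since $\mu_\Lambda$ is a sheaf, $V\mapsto\Delta_V=l_Vr_V$ is a cosheaf with values in $\mathrm{End}(\mathcal C)$.

Put $\Psi_V=r_V\Psi l_V$, and define sheaves by
$$\Gamma(V;\mathcal H^*(\Psi))=\mathrm{Hom}(\Delta_V,\Psi)=\mathrm{Hom}(\mathrm{Id},\Psi_V),$$
$$\Gamma_c(V;\mathcal H_*(\Psi))=\mathrm{tr}(\Psi\Delta_V)=\mathrm{tr}(\Psi_V).$$
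These are the Hochschild cohomology and homology of $\mathcal C_V$ with coefficients in $\Psi_V$.

A section of $\mathcal H^*(\Psi)$ over $W$ gives compatible bimodule maps $\mathrm{Id}\to\Psi_V$ for $V\subset W$. Hochschild homology is functorial in the category and the bimodule, so we obtain maps
$$\Gamma_c(V;o_\Lambda)\xrightarrow{a}HH(\mathcal C_V)\to\mathrm{tr}(\Psi_V),$$
natural in $V$. These form a map of sheaves $o_\Lambda|_W\to\mathcal H_*(\Psi)|_W$. This defines the cap product.

Its restriction to $W$ depends only on $\Psi_W$. To check invertibility at $p$, we may therefore replace $\Lambda$ by a small star at $p$ and trivialize $o_\Lambda$. Then $\mathcal C$ is the stalk category, and we must show that
$$\kappa:\mathrm{Hom}(\mathrm{Id},\Psi)=\mathcal H^*(\Psi)_p\to\mathcal H_*(\Psi)_p[-d]$$
is invertible.

**Step 1: there is some isomorphism $\theta:\mathcal H_*(\Psi)_p[-d]\simeq\mathcal H^*(\Psi)_p$, natural in $\Psi$.**

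By Lemma 3.2, choose a chart in which Lemma 3.3 applies at $p$. Let $s:\mathcal C\to\mathcal D$ be the embedding (2). Let $\Lambda'$ be a small star at $p$ in $Z_{\mathcal S}\subset S^*M$, and let $\mathcal C'$ be its microsheaf category. Write $m:\mathcal D\to\mathcal C'$ for microlocalization. The inclusion $i:\mathcal C\to\mathcal C'$ is then $ms$.

Inclusions are fully faithful and commute with restrictions. Therefore $i^L\Delta'_Vi=\Delta_{V\cap\Lambda}$. By adjunction and cyclicity of the trace, both sheaves $\mathcal H^*(\Psi)$ and $\mathcal H_*(\Psi)$ are unchanged when $\Psi$ is replaced by
$$i\Psi i^L=m(s\Psi s^L)m^L .$$
It thus suffices to identify the two functors
$$\Theta\mapsto\mathcal H_*(m\Theta m^L)_p[-d],\qquad\Theta\mapsto\mathcal H^*(m\Theta m^L)_p$$
on $\mathrm{End}(\mathcal D)$. Both are $R$-linear and preserve colimits. For the second functor, this uses the smoothness of $\mathcal C'$ (Corollary 3.4).

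The compact objects of $\mathcal D$ are the sheaves with perfect stalks. For compact $G$, let $G^\flat:\mathcal D\to\mathrm{Mod}_R$ be left adjoint to $N\mapsto G\otimes N$. As a representation of the opposite poset, $G^\flat$ is the stalkwise dual of $G$. So $G\mapsto G^\flat$ identifies $(\mathcal D^\omega)^{op}$ with $(\mathcal D^\vee)^\omega$.

Since $\mathrm{End}(\mathcal D)=\mathcal D\otimes\mathcal D^\vee$, it suffices to compare our two functors on $\Theta=F\otimes G^\flat$, naturally in compact $F$ and $G$. For such $\Theta$, adjunction gives
$$\mathcal H^*(m\Theta m^L)=\mu hom(G,F)$$
and
$$\mathrm{Hom}_R\big(\Gamma_c(V;\mathcal H_*(m\Theta m^L)),N\big)=\Gamma(V;\mu hom(F,G\otimes N)).$$
For relatively compact subanalytic $V$, the module $\Gamma(V;\mu hom(F,G))$ is perfect, and the last expression is its tensor product with $N$. Hence
$$\Gamma_c(V;\mathcal H_*(m\Theta m^L))=\Gamma(V;\mu hom(F,G))^\vee .$$
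Apply this to $V=\Lambda'$ and $V=\Lambda'\setminus p$, and take the cofibre. We get
$$\mathcal H_*(m\Theta m^L)_p=(\mathbb D\,\mu hom(F,G))_p .$$
Now (F5) provides $\theta$.

**Step 2: $\kappa$ is invertible.**

By Yoneda, $\theta\kappa$ is precomposition with a natural transformation $z:\mathrm{Id}\to\mathrm{Id}$. Put $e=\theta^{-1}(\mathrm{id})$. Naturality gives
$$\kappa(\mathrm{id})=z_*e\quad\text{in }\pi_d\mathcal H_*(\mathrm{Id})_p.$$
This equality of germs holds on some neighbourhood $W$ of $p$.

Let $q\in W$ be regular, and let $V$ be a small disc around $q$, so that $\mathcal C_V\simeq\mathrm{Mod}_R$. The object $P=l_V(R)$ corepresents the microstalk at $q$. We have
$$\mathcal H_*(\mathrm{Id})_q[-d]\simeq\mathrm{Hom}(P,P),$$
and $z_*$ acts by composition with $z_P$.

By Theorem A(2), the germ at $q$ of the cap product with $\mathrm{id}$ is a unit multiple of $\mathrm{id}_P$. So $z_P$ has a right inverse. Since $z$ is natural, $z_P$ commutes with all endomorphisms of $P$ and is therefore invertible.

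It follows that, for every $F\in\mathcal C$, the map $z_F$ is an isomorphism on all microstalks at regular points of $W$. By (F4), its cone vanishes on $W$, and hence in the stalk category $\mathcal C$. So $z$ is invertible, and so is $\kappa$. ∎

## 7. Proof of Theorem C

**Smoothness.** For a star $V$, the bimodule $\Delta_V$ is compact by Corollary 3.4. So $\Delta_W$ is compact whenever $W$ is a finite union of open stars of simplices.

Choose such a $W$ containing $W_1=\Lambda\setminus(\partial\Lambda\times[1,\infty))$. The composite $\Delta_{W_1}\to\Delta_W\to\mathrm{Id}$ is invertible because of the collar. Thus $\mathrm{Id}$ is a retract of a compact bimodule, and $\mathcal C$ is smooth. The same argument applies to $\mathcal B$, using $\partial\Lambda\times(1,2)\subset U_\infty$.

**The class.** For any $E$, the map $a$ gives
$$\Gamma(\Lambda_c;o_\Lambda)=\mathrm{cofib}\big(\Gamma_c(U_\infty;o_\Lambda)\to\Gamma_c(\Lambda;o_\Lambda)\big)\longrightarrow E(\mathcal C,\mathcal B),\tag{4}$$
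where $E(\mathcal C,\mathcal B)=\mathrm{cofib}(E(\mathcal B)\to E(\mathcal C))$.

For $E=HH$, an orientation is an equivariant map $R[d]\to\Gamma(\Lambda_c;o_\Lambda)$. Its image is a class
$$[\Lambda]\in\pi_dHH(\mathcal C,\mathcal B)^{hS^1}.$$

**Nondegeneracy.** Write $c:lr\to\mathrm{Id}$ for the counit. By [BD1], the class induces a map of cofibre sequences
$$\begin{array}{ccccc}
\mathrm{Id}^!&\to&(lr)^!&\to&\mathrm{cofib}(c^!)\\
\downarrow&&\downarrow&&\downarrow\\
\mathrm{cofib}(c)[-d]&\to&lr[1-d]&\to&\mathrm{Id}[1-d].
\end{array}$$
We must show that the vertical maps are invertible.

The functors $\mathrm{tr}(\Psi\circ-)$ are jointly conservative. For compact $\Theta$, we have $\mathrm{tr}(\Psi\Theta^!)=\mathrm{Hom}(\Theta,\Psi)$. After applying these functors, the first two vertical maps become the cap products with $[\Lambda]$ and with its boundary:
$$\Gamma(\Lambda;\mathcal H^*(\Psi))\to\Gamma(\Lambda_c;\mathcal H_*(\Psi))[-d],$$
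$$\Gamma(U_\infty;\mathcal H^*(\Psi))\to\Gamma_c(U_\infty;\mathcal H_*(\Psi))[1-d].$$

The first is the isomorphism of Theorem B followed by restriction to $\Lambda_c$. The second is that isomorphism followed by multiplication by the generator of $H^1_c((0,\infty))$. Both are invertible, because $\mathcal H_*(\Psi)$ is constant along the collar and $\partial\Lambda$ is compact. Hence the third vertical map is invertible too.

The argument for the second map applies to every bimodule over $\mathcal B$. So the boundary class is nondegenerate on $\mathcal B$.

**Compatibilities.** The map (4) comes from a map of precosheaves that is natural in $\Lambda$. For $\Lambda\subset\Lambda'$ with compatible collars and orientations, the localization functors therefore send $[\Lambda']$ to $[\Lambda]$. This is stop removal.

If $\Lambda$ is cut along a collar, its orientation is glued from its restrictions to the pieces. By naturality in the open set, $[\Lambda]$ is then glued from the classes of the pieces. ∎

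## 8. K-theory

**Proof of Theorem D.** Apply the naturality of (4) to the equivariant Dennis trace $K\to HH$, where $K$ carries the trivial circle action.

For a stable polarization $\ell$, Theorem A(3) identifies $o^K_\Lambda\to o_\Lambda^{HH}$ with $\mathbb S^\ell\otimes K(R)\to\mathbb S^\ell\otimes R$. A framing gives a section of $\mathbb S^\ell[-d]$ that maps to the orientation. This proves (1).

Now let $R=\mathbb Z$. In the polarized case, an orientation orients $\ell$, and
$$\pi_d\Gamma(\Lambda_c;\mathbb S^\ell)\otimes\mathbb Q=H^0(\Lambda_c;\mathbb Q).$$
So a positive multiple of the orientation lifts to $\mathbb S^\ell$, and hence to $o^K_\Lambda$.

In general, the obstructions to lifting the orientation to $o^K_\Lambda$ lie in $H^{i+1}(\Lambda_c;K_i(\mathbb Z))$ for $i\ge1$. If $d\le5$, only $i\le4$ occur. These groups $K_i(\mathbb Z)$ are finite, by Quillen and Borel, so a multiple lifts.

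In both cases the lift induces the correct equivariant class, since $\pi_d\Gamma(\Lambda_c;\mathbb Z[d])^{hS^1}=H^0(\Lambda_c;\mathbb Z)$. ∎

**Proof of Corollary E.** Here $d=m+1\le5$, so Theorem D gives a relative class. Its boundary $b\in K_m(\mathrm{Loc}\,\Sigma)$ maps to zero in $K_m(\mathcal C)$.

By construction, $b$ lies in the image of
$$\Gamma_c(U_\infty;H_\Lambda)=\Sigma_+\otimes K(\mathbb Z)\to K(\mathrm{Loc}\,\Sigma),$$
which is the assembly map. Since $m\leq4$, we have $\pi_m(\Sigma_+\otimes K(\mathbb Z))_{\mathbb Q}=H_m(\Sigma;\mathbb Q)$. By Theorem A(2), the orientation of $\Lambda$ orients $\Sigma$, and rationally $b$ is the assembly of a nonzero multiple of $[\Sigma]$.

Let $F$ extend $\rho$. Corepresentatives of microstalks generate $\mathcal C^\omega$, so $\mathrm{Hom}(-,F)^\vee$ is an exact functor $\mathcal C^\omega\to\mathrm{Perf}(\mathcal O)$. Its composite with $l$ is $\mathrm{Hom}(-,\rho)^\vee$. Composing further with assembly gives the map $\Sigma_+\to K(\mathcal O)$ that classifies $\rho$. Therefore $\rho_*[\Sigma]=0$ rationally.

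For a surface and rank one, the image of $[\Sigma]$ in $H_2(\mathcal O^\times;\mathbb Q)=\bigwedge^2(\mathcal O^\times\otimes\mathbb Q)$ is $\sum x_i\wedge y_i$. This maps to $\pm\sum\{x_i,y_i\}$. ∎

**Proof of Corollary F.** The inverse dualizing bimodule of $\mathrm{Perf}(\check X)$ is $\omega_{\check X}^{-1}[-\dim\check X]$. So Theorem C forces $\dim\check X=d$. The Calabi–Yau class is then a nowhere vanishing form
$$\omega\in HH_d(\check X)=H^0(\check X,\Omega^d).$$
By Theorem D, $\omega$ is the Dennis trace of an element of $K_d(\check X)_{\mathbb Q}$.

Restrict to the function field. The trace respects Adams weights [CHW], so it factors through the weight $d$ part of $K_d$. That part is rational Milnor K-theory [So], on which the trace is $d\log$ up to a rational normalization. This gives the stated expression for $\omega$.

Let $U\subset\check X$ be a dense open set on which all the $f_i$ are units. Then $\omega$ is a nonzero logarithmic form on $U$. By [De], its class is nonzero and lies in $F^dH^d(U)$. The class also lies in $(2\pi i)^dH^d(U;\mathbb Q)$, so it is not in $W_{2d-1}$.

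Since this class is restricted from $\check X$, we conclude that $\mathrm{Gr}^W_{2d}H^d(\check X)\ne0$. For any normal crossings compactification, this group is a subquotient of $H^0$ of the zero-dimensional boundary strata. Such a stratum therefore exists. ∎

## References

- [AEN] D. Álvarez-Gavela, Y. Eliashberg, D. Nadler, *Positive arborealization of polarized Weinstein manifolds*, arXiv:2011.08962.
- [ALW] D. Álvarez-Gavela, T. Large, A. Ward, *On arborealization, Maslov data, and lack thereof*, arXiv:2503.09783.
- [Be] A. Beilinson, *Topological ε-factors*, Pure Appl. Math. Q. 3 (2007).
- [BD1] C. Brav, T. Dyckerhoff, *Relative Calabi–Yau structures*, Compos. Math. 155 (2019).
- [BD2] C. Brav, T. Dyckerhoff, *Relative Calabi–Yau structures II*, Selecta Math. 27 (2021).
- [CCGLS] D. Cooper, M. Culler, H. Gillet, D. Long, P. Shalen, *Plane curves associated to character varieties of 3-manifolds*, Invent. Math. 118 (1994).
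- [CHW] G. Cortiñas, C. Haesemeyer, C. Weibel, *Infinitesimal cohomology and the Chern character to negative cyclic homology*, Math. Ann. 344 (2009).
- [CL] M. Christ, E. Lampetti, *Lagrangian structures on the derived moduli of constructible sheaves*, arXiv:2603.04983.
- [Cz] M. Czapla, *Definable triangulations with regularity conditions*, Geom. Topol. 16 (2012).
- [De] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).
- [DGG] T. Dimofte, M. Gabella, A. Goncharov, *K-decompositions and 3d gauge theories*, JHEP (2016).
- [Ef] A. Efimov, *K-theory and localizing invariants of large categories*, arXiv:2405.12169.
- [Ga] S. Ganatra, *Cyclic homology, $S^1$-equivariant Floer cohomology, and Calabi–Yau structures*, arXiv:1912.13510.
- [GKS] S. Guillermou, M. Kashiwara, P. Schapira, *Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems*, Duke Math. J. 161 (2012).
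- [GPS] S. Ganatra, J. Pardon, V. Shende, *Microlocal Morse theory of wrapped Fukaya categories*, Ann. of Math. 199 (2024).
- [Gu] S. Guillermou, *Sheaves and symplectic geometry of cotangent bundles*, Astérisque 440 (2023).
- [GV] S. Guillermou, C. Viterbo, *The singular support of sheaves is γ-coisotropic*, Geom. Funct. Anal. 34 (2024).
- [HSS] M. Hoyois, S. Scherotzke, N. Sibilla, *Higher traces, noncommutative motives, and the categorified Chern character*, Adv. Math. 309 (2017).
- [KL] C. Kuo, W. Li, *Relative Calabi–Yau structure on microlocalization*, arXiv:2408.04085.
- [KS] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.
- [Ku] C. Kuo, *Wrapped sheaves*, Adv. Math. 415 (2023).
- [La] O. Lazarev, *Geometric and algebraic presentations of Weinstein domains*, arXiv:1910.01101.
- [Lu] J. Lurie, *Higher Algebra*, 2017.
- [LZ] W. Li, B. Zhang, *Cyclic homology of sheaf categories*, arXiv:2611.21205.
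- [Na] D. Nadler, *Wrapped microlocal sheaves on pairs of pants*, arXiv:1604.00114.
- [NS] D. Nadler, V. Shende, *Sheaf quantization in Weinstein symplectic manifolds*, arXiv:2007.10154.
- [RS] M. Robalo, P. Schapira, *A lemma for microlocal sheaf theory in the ∞-categorical setting*, Publ. RIMS 54 (2018).
- [Sh] V. Shende, *Microlocal category for Weinstein manifolds via the h-principle*, Publ. RIMS 57 (2021).
- [So] C. Soulé, *Opérations en K-théorie algébrique*, Canad. J. Math. 37 (1985).
- [ST] V. Shende, A. Takeda, *Calabi–Yau structures on topological Fukaya categories*, arXiv:1605.02721.
- [Z1] B. Zhang, *Non-linear microlocal cut-off functors*, arXiv:2406.02725.
- [Z2] B. Zhang, *A remark on continuous K-theory and Fourier–Sato transform*, arXiv:2506.02329.
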